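\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
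\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ov}[1]{\overline{#1}}

\title{An integral multiplicity formula for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hecke module of integral automorphic forms on a definite unitary group at an endoscopic maximal ideal, in minimal level and Fontaine--Laffaille weight and under a big image assumption. It is the even or the odd part of a Galois deformation ring, according to the sign in Arthur's multiplicity formula. No hypothesis on Selmer groups or $L$-values is needed.
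\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

At minimal level, the Taylor--Wiles method shows that integral automorphic forms are free over a Galois deformation ring \cite{Dia,CHT,Tho12}, provided that the residual representation $\ov\rho$ is irreducible with big image. This paper finds the statement which replaces freeness when $\ov\rho=\ov\rho_1\oplus\ov\rho_2$ is endoscopic.

Let $F$ be an imaginary CM field which is unramified over its maximal totally real subfield $F^+$ at all finite places. Let $n=n_1+n_2\ge 3$ with $n_1,n_2\geq 1$, and let $G$ be the unitary group of the standard Hermitian form on $\OO_F^n$. It is reductive over $\OO_{F^+}$ and compact at infinity.

\begin{defn}\label{def:pair}
An \textbf{endoscopic pair} consists of regular algebraic cuspidal automorphic representations $\pi_i$ of $\GL_{n_i}(\A_F)$, for $i=1,2$, with the following properties:
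\begin{enumerate}
\item $\Pi_i=\pi_i\otimes|\det|^{(n-n_i)/2}$ is conjugate self-dual.
\item $\Pi_1\boxplus\Pi_2$ is regular algebraic, and is unramified at the places which are inert over $F^+$.
\end{enumerate}
Its \textbf{sign} is $+$ if $\Pi_1\boxplus\Pi_2$ is the base change of an automorphic representation of $G$ which is spherical at all inert places, and is $-$ otherwise.
\end{defn}

The sign is computed by Arthur's multiplicity formula and depends only on the weights of $\pi_1$ and $\pi_2$ (Lemma \ref{lem:sign}). Let $\rho_i$ be the $p$-adic Galois representation of $\pi_i$, with coefficients in a ring of integers $\OO$ with residue field $k$, and put $\rho=\rho_1\oplus\rho_2$. We attach to the pair the following objects, which are defined precisely in Sections \ref{sec:setup} and \ref{sec:galois}.
\begin{itemize}
\item $M$ is the module of $\OO$-valued automorphic forms on $G$ of the weight and level of $\rho$, localized at the maximal ideal $\m$ of $\ov\rho$. Its Hecke algebra is $\TT$.
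\item $R$ is the minimal conjugate self-dual deformation ring of $\ov\rho$. Conjugation by $s=\diag(1_{n_1},-1_{n_2})$ is an involution of $R$, with eigenspaces $R^+$ and $R^-$. There is a natural surjection $R^+\to\TT$.
\item $d$ is the dimension of the Selmer group $H^1_f(F,\Hom(\ov\rho_2,\ov\rho_1))$.
\end{itemize}
We prove two theorems.

\begin{thm}\label{thm:main1}
Let $(\pi_1,\pi_2)$ be an endoscopic pair of sign $\varepsilon$, and let $p>2(n+1)$ be a prime which is unramified in $F$. Let $S$ be a finite set of places of $F^+$ which split in $F$, containing the set $S_p$ of $p$-adic places. Suppose that:
\begin{enumerate}
\item[(H1)] $\pi_1$ and $\pi_2$ are unramified outside $S-S_p$. For each $\tau:F\hookrightarrow\ov\Q_p$, any two $\tau$-Hodge--Tate weights of $\rho$ differ by at most $p-2$.
\item[(H2)] $H^0(G_{F_{\tilde v}},\ad\ov\rho(1))=0$ for each place $\tilde v$ of $F$ above $S-S_p$.
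\item[(H3)] $\Hom(\ov\rho_2,\ov\rho_1)$ is absolutely irreducible on $G_{F(\zeta_p)}$.
\item[(H4)] There are $\sigma_0\in G_F$, an eigenvalue $\ov a$ of $\ov\rho_1(\sigma_0)$ and an eigenvalue $\ov a'$ of $\ov\rho_2(\sigma_0)$ such that both are simple roots of $\det(X-\ov\rho(\sigma_0))$ and $\ov a=\omega(\sigma_0)\ov a'$. Here $\omega$ is the mod $p$ cyclotomic character.
\end{enumerate}
Then there is an isomorphism of $R^+$-modules
\[M\cong R^{\varepsilon}.\]
\end{thm}

Call an eigenform on $G$ \emph{stable} if its base change is cuspidal. Let $\TT^{\mathrm{st}}$ be the quotient of $\TT$ which acts faithfully on the stable forms in $M$.

\begin{thm}\label{thm:main2}
Keep the hypotheses of Theorem \ref{thm:main1}.
\begin{enumerate}
\item The space of mod $p$ automorphic forms killed by $\m$ has dimension $1$ if $\varepsilon=+$, and dimension $d$ if $\varepsilon=-$.
\item For either sign, a stable eigenform occurs in $M$ if and only if $d>0$.
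\item If $\varepsilon=+$, then $R^+\cong\TT$ and $M$ is free of rank one over $\TT$. The ring $\TT$ is Gorenstein, and it is a complete intersection if and only if $d\le 1$.
\item If $\varepsilon=+$ and $\lambda:\TT\to\OO$ is the eigensystem of $(\pi_1,\pi_2)$, then
\[\#\bigl(\TT^{\mathrm{st}}\otimes_{\TT,\lambda}\OO\bigr)=\#H^1_f\bigl(F,\Hom(\rho_2,\rho_1)\otimes\Q_p/\Z_p\bigr)<\infty .\]
\end{enumerate}
\end{thm}

The number $d$ can be arbitrarily large, and (H2)--(H4) hold for all large $p$ in natural examples; see Remark \ref{rem:examples}.

The conjectures of Emerton and Zhu describe integral automorphic forms by coherent sheaves on stacks of Langlands parameters, and are meant to extend the Arthur--Kottwitz multiplicity formula to integral coefficients; see \cite[\S 4.7]{Zhu}, \cite{Zhu25} and \cite[\S 9]{EGH}. Over function fields, with rational coefficients, there is a result of this kind at elliptic parameters \cite{LZ}. In our situation the stack is $[\operatorname{Spf}R/\{\pm1\}]$ up to the centre, and one expects the sections of a line bundle on it. This is what Theorem \ref{thm:main1} provides. We do not use the conjectural formalism.

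The earlier results that we know of are of three types. The automorphy lifting theorems of Thorne \cite{Tho15} and Allen--Newton--Thorne \cite{ANT} allow residual representations like ours. They concern characteristic zero points, and assume ordinarity and a Steinberg place, which excludes endoscopic forms. Berger--Klosin \cite{BK} prove integral $R=\TT$ theorems for residual representations with two constituents, assuming that a Selmer group is one-dimensional and that a congruence module is large enough. Finally, congruences between endoscopic and stable forms are known to produce Selmer classes, by Hida--Tilouine \cite{HT} for CM forms and by \cite{AK,BDS,HP} for Yoshida lifts. That is the analogue of the inequality $\le$ in Theorem \ref{thm:main2}(4). Our theorem also goes in the opposite direction, from Selmer classes to congruences, and it does so even when the endoscopic lift does not exist on $G$. We do not treat residual representations with three or more constituents.

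Here is an outline of the proof. Write $\ad\ov\rho=\fh\oplus W$, where $\fh$ is block diagonal. Taylor--Wiles primes cannot kill the dual Selmer group of $W$, so $d$ relations survive in the patched deformation ring. We show that the primes can be chosen to make these relations generic: they become $Bx=0$, where the entries of the $d\times d$ matrix $B$ and of the vector $x$ are independent variables. The patched ring then has an endoscopic and a stable component, and we must find out how the patched module is glued along their intersection. For this we add a single level raising place, which contributes a third component. A parity argument with divisors on the third component forces the gluing.

We use Thorne's Taylor--Wiles primes of parahoric level \cite{Tho12}. The idea of identifying a patched module through its self-duality and a divisor class group is Manning's \cite{Man}. Level raising by means of a pairing goes back to Ribet \cite{Rib}, and our local condition at that place is of Ramakrishna's type \cite{Ram}. The Heisenberg extensions with which we choose primes are analogues of the governing fields in \cite{Smi}. Dotto--Thorne \cite{DT} also patch without killing the dual Selmer group, in order to prove modularity theorems in rank two by a Skinner--Wiles argument.

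We rely on the endoscopic classification for unitary groups and generic parameters \cite{Mok,KMSW,CZ}, in the form stated as Theorem \ref{thm:arthur}. The last inputs to that classification are supplied by the preprints \cite{AGIKMS,HD}.

\subsection{Notation}

We fix an isomorphism $\ov\Q_p\cong\C$ and a sufficiently large finite extension $E/\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. The $p$-adic cyclotomic character is $\chi$, and Frobenius elements are geometric. Galois representations are normalized as in \cite{BLGGT}, and we use the matching normalization of the local Langlands correspondence. Thus the trivial representation of $\GL_n$ has Frobenius eigenvalues $1,q,\dots,q^{n-1}$.

We write $\Gamma=G_{F^+}$, $\Gamma_v$ for a decomposition group, and $\Gamma_T$ for the largest quotient unramified outside $T$ and infinity. If $v$ splits in $F$, then $\tilde v$ is a chosen place above it. We use the group $\GG_n$ of \cite[\S 2.1]{CHT}. All homomorphisms from $\Gamma$ to $\GG_n$ or $\GG_{n_i}$ have multiplier $\chi^{1-n}\delta_{F/F^+}^n$, which is $-1$ on complex conjugations. For a module with an involution, the superscripts $\pm$ denote the eigenspaces, whose elements we call even and odd. The coboundary operator on cochains is $\partial$.

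\section{Self-dual modules over a variety of complexes}\label{sec:algebra}

Fix $d\ge0$ and $r\geq 0$. Let $C=(c_{ij})$ be a matrix of variables with $1\le i\le d$ and $0\le j\le d$. Let $B$ be the square matrix obtained by deleting column $0$, and let $D=\det B$. With $x=(x_0,\dots,x_d)^t$, put
\begin{gather*}
\Lambda=\OO[[c_{ij},u,t_1,\dots,t_r]],\\
\RR=\Lambda[[x_0,\dots,x_d]]/(Cx,\,ux_0),\qquad R_\infty=\RR/(x_0).
\end{gather*}
These rings carry the $\Lambda$-linear involution $x\mapsto-x$. Put $P=\RR^+$ and $X=\Spec P$. For the rest of this section we assume $d\ge1$.

The scheme $X$ is the union of the images of the loci
\[X_1:\ x=0,\qquad X_2:\ x_0=D=0,\qquad X_3:\ u=0,\]
to which we give the reduced structure. Thus $X_1=\Spec\Lambda$. Write $X_{ij}=X_i\cap X_j$. All of these are obtained by completion at the origin from $\OO$-schemes of finite type. Completion is a regular morphism, so local computations can be made before completing.

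Consider tuples $(C,t,\ell,y)$, where $\ell\in\PP^d_\OO$ is a line with $C\ell=0$ and $y\in\ell^{\otimes2}$. They form a vector bundle over $\PP^d_\OO$. Setting $u=0$ and $x\otimes x=y$ maps it properly onto the uncompleted $X_3$. Let $\widetilde X_3\to X_3$ be the base change to $X$. Define $\widetilde X_2\to X_2$ in the same way from tuples $(C,u,t,\ell,y)$ in which $\ell$ lies in the hyperplane $x_0=0$. The closed fibres of these two maps are $\PP^d_k$ and $\PP^{d-1}_k$.

\begin{lem}\label{lem:geometry}
\begin{enumerate}
\item $\RR$ and $R_\infty$ are reduced complete intersections of dimension $\dim\Lambda$. The irreducible components of $X$ are $X_1,X_2,X_3$, and each $X_{ij}$ is irreducible of codimension one.
\item Let $\fq$ be a height one prime of $P$. If $\fq$ is the generic point of $X_{ij}$, then the local rings of $X_i$ and $X_j$ at $\fq$ are discrete valuation rings, and $P_\fq$ is their fibre product over the residue field. Otherwise $P_\fq$ is a discrete valuation ring.
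\item At the generic point of $X_1\cap X_2\cap X_3$, the scheme $X_3$ is regular of dimension two, the divisors $X_{13}$ and $X_{23}$ cross transversally, and $X_{23}$ is cut out by $D$.
\item For $i=2,3$, the scheme $\widetilde X_i$ is regular and integral, and $\widetilde X_i\to X_i$ is an open immersion away from a subset of codimension two. The divisor of $\widetilde X_3$ which corresponds to $X_{23}$ is the pullback of a hyperplane in $\PP^d_\OO$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\widetilde X_i$ is regular, and is proper over a local scheme with connected closed fibre. It is therefore integral, and a count of variables gives its dimension as $\dim\Lambda$. The same argument shows that the divisor $\ell\subset\{x_0=0\}$ of $\widetilde X_3$ is integral. Its image is $X_{23}$. The loci $X_{12}$, $X_{13}$ and $X_1\cap X_2\cap X_3$ are the spectra of $\Lambda/(D)$, $\Lambda/(u)$ and $\Lambda/(u,D)$, which are normal domains. The dimension count shows that $\RR$ and $R_\infty$ are complete intersections.

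We use two charts. Where $C$ has rank $d$, its kernel is generated by the vector of signed maximal minors, whose $0$-th entry is $D$. Write $x$ as $\tau$ times this vector. Then $\RR$ is given by $uD\tau=0$ and $R_\infty$ by $D\tau=0$. So $X$ is given by
\[uDy=0,\qquad y=\tau^2,\]
and $X_1,X_2,X_3$ are $y=0$, $D=0$ and $u=0$. Since $B$ has rank at least $d-1$ here, this is a strict normal crossings divisor. This proves (3), and shows that $\RR$ and $R_\infty$ are generically reduced, hence reduced.

Where $x\ne0$, the involution acts freely and the equations $Cx=0$ eliminate one column of $C$. Only the equation $ux_0=0$ remains, so we again have normal crossings.

The complement of the two charts is the locus where $x=0$ and $C$ has rank less than $d$. It has codimension two in $X$, which proves (2). Over both charts $\ell$ is determined by the point of $X_i$, and $\widetilde X_i\to X_i$ is an isomorphism. The preimage of the complement is defined by $y=0$ and the vanishing of the determinant of $C$ on $\OO^{d+1}/\ell$. It has codimension two, which proves (4).
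\end{proof}

\begin{defn}
A $P$-module $L$ is \textbf{unimodular} if it is maximal Cohen--Macaulay, has generic rank at most one on each $X_i$, and is equipped with a $P$-bilinear pairing which induces an isomorphism $L\cong\Hom_P(L,P)$.
\end{defn}

\begin{lem}\label{lem:models}
The ring $P$ is Gorenstein. The modules $R_\infty^+$ and $R_\infty^-$ admit unimodular pairings, and their ranks on $(X_1,X_2,X_3)$ are $(1,1,0)$ and $(0,1,0)$.
\end{lem}

\begin{proof}
Each of $\RR$ and $R_\infty$ is obtained from $\Lambda$ by adjoining odd variables and dividing by the same number of odd equations. The usual generator of its canonical module is therefore even. As $2$ is invertible, $P$ and $R_\infty^\pm$ are Cohen--Macaulay, $\omega_P=\omega_\RR^+\cong P$, and $\Hom_P(R_\infty^\pm,\omega_P)=\omega_{R_\infty}^\pm\cong R_\infty^\pm$. The ranks can be read off in the first chart.
\end{proof}

Let $K_i$ be the function field of $X_i$. If a unimodular module $L$ has rank one on $X_i$, let $\disc_i(L)\in K_i^\times/K_i^{\times2}$ be the class of $\langle e,e\rangle$ for a basis $e$ of $L\otimes K_i$.

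\begin{lem}\label{lem:parity}
Let $L$ be unimodular of rank one on $X_i$, and let $\fq\in X_i$ be a height one prime. Then $\disc_i(L)$ has even order at $\fq$ if and only if $L_\fq$ is free over $P_\fq$. This holds automatically unless $\fq$ is the generic point of some $X_{ij}$.
\end{lem}

\begin{proof}
If $L_\fq$ is free with basis $e$, then $\langle e,e\rangle$ is a unit. Suppose that it is not free. Then $P_\fq$ is not a discrete valuation ring, so $P_\fq=A_i\times_\kappa A_j$ as in Lemma \ref{lem:geometry}(2). If $L$ has rank zero on $X_j$, then $L_\fq\cong A_i$. Otherwise $L_\fq$ is a submodule of $A_i\oplus A_j$ which surjects onto both factors. It contains $\m_{A_i}\oplus\m_{A_j}$, and it would be free if its image in $\kappa^2$ were a line. So $L_\fq=A_i\oplus A_j$. In both cases $A_i$ is an orthogonal summand. Since $\Hom_{P_\fq}(A_i,P_\fq)=\m_{A_i}$, a generator of this summand pairs with itself to a uniformizer.
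\end{proof}

\begin{prop}\label{prop:classify}
Let $M$ and $N$ be unimodular, where $M$ is nonzero and has rank zero on $X_3$. Suppose that there is a $P$-linear map $\beta:M\to N$ with
\[\langle\beta f,\beta f'\rangle=u\langle f,f'\rangle\qquad(f,f'\in M).\]
Then $M\cong R_\infty^+$ if $M$ has rank one on $X_1$, and $M\cong R_\infty^-$ otherwise.
\end{prop}

\begin{proof}
\emph{Step 1: if $M$ has rank one on $X_1$, then it is free at the generic point of $X_{12}$.} The module $M$ is not free at the generic point of $X_{13}$, and $\Lambda$ is factorial. By Lemma \ref{lem:parity}, $\disc_1(M)$ is the class of $uD^e$ times a unit of $\Lambda$, for some $e\in\{0,1\}$. We have to show that $e=0$.

The hypothesis on $\beta$ shows that $N$ has rank one on $X_1$ and that $\disc_1(N)$ is the class of $D^e$ times a unit. This has even order along $X_{13}$, so $N$ is free at the generic point of $X_{13}$. In particular $N$ has rank one on $X_3$. Let $h$ be the pairing of a local basis at that point with itself. It is a unit there, and represents both $\disc_1(N)$ and $\disc_3(N)$.

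By Lemma \ref{lem:parity}, $\disc_3(N)$ has even order along every prime divisor of $X_3$ other than $X_{23}$. Let $e'\in\{0,1\}$ be its parity along $X_{23}$. The local ring of $X_3$ at the point in Lemma \ref{lem:geometry}(3) is factorial, so $h|_{X_3}$ is the product of $D^{e'}$, a unit of this ring and a square. Now consider the order of $h|_{X_{13}}$ along $D=0$. Computed from $X_1$ it has parity $e$, and computed from $X_3$ it has parity $e'$. So $e=e'$.

By Lemma \ref{lem:geometry}(4), the principal divisor of $h$ on $\widetilde X_3$ is $e$ times the pullback of a hyperplane plus twice a divisor. Restricting the associated line bundles to the closed fibre shows that $\OO(e)$ is a square in $\operatorname{Pic}(\PP^d_k)$. Hence $e=0$.

\emph{Step 2: comparison with the model.} Let $L=R_\infty^+$ if $M$ has rank one on $X_1$, and let $L=R_\infty^-$ otherwise. By Step 1 and Lemma \ref{lem:models}, the modules $M$ and $L$ have the same ranks and are free at the same height one primes. So $\disc_2(M)/\disc_2(L)$ has even divisor on $\widetilde X_2$, and it comes from $H^1_{\text{\'et}}(\widetilde X_2,\mu_2)$. By proper base change this group is
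\[H^1_{\text{\'et}}(\PP_k^{d-1},\mu_2)=\OO^\times/\OO^{\times2}.\]
After scaling the pairing on $L$ by an element of $\OO^\times$, there is therefore an isometry $M\otimes K_2\cong L\otimes K_2$.

Suppose that $L=R_\infty^+$. Then $\disc_1(M)/\disc_1(L)$ has even divisor on $\Spec\Lambda$, so it is the class of a constant $\gamma\in\OO^\times$. Both modules are free at the generic point $\fq$ of $X_{12}$, and their invariants $\disc_2$ agree. So $\gamma$ is a square in the residue field at $\fq$. Since $\Lambda/(D)$ is normal with residue field $k$, it is a square in $\OO$. We thus have an isometry over $K_1$ as well. Under the two isometries, a basis of $M_\fq$ is $(b_1,b_2)\in K_1\times K_2$ times a basis of $L_\fq$, where $(b_1^2,b_2^2)\in P_\fq^\times$. Hence $b_1$ and $b_2$ are units whose residues agree up to sign. After changing the sign of the isometry over $K_1$ if necessary, we get $M_\fq=L_\fq$.

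At every other height one prime of the support, and at all of them if $L=R_\infty^-$, both modules are rank one lattices over a discrete valuation ring. They are self-dual for the same pairing, so they are equal. A maximal Cohen--Macaulay module is determined inside its generic fibre by its localizations in height one. Therefore $M\cong L$.
\end{proof}

\section{Representation theory of $\GL_n$ at a level raising place}\label{sec:local}

In this section $F_w$ is a local field of characteristic zero, with uniformizer $\varpi_w$ and residue field of order $q$ prime to $p$. Fix a Frobenius lift $\varphi\in G_{F_w}$ and a topological generator $\tau$ of tame inertia. Let $\ov\varrho:G_{F_w}\to\GL_n(k)$ be unramified. Assume that $\ov a$ and $\ov a'=q\ov a$ are distinct simple eigenvalues of $\ov\varrho(\varphi)$.

For a lift $\varrho$ of $\ov\varrho$, let $a,a'$ be the eigenvalues of $\varrho(\varphi)$ which lift $\ov a,\ov a'$, and let $e_a,e_{a'}$ be the corresponding projectors. Write $\det(X-\varrho(\varphi))=(X-a)A(X)$ and put
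\begin{equation}\label{eq:u}
u=\frac{q^{n-1}A(qa)}{aA(a)}.
\end{equation}
This is a unit multiple of $a'-qa$. Let $\DD_w$ be the local deformation problem defined by the equation $\varrho(\tau)-1=e_a(\varrho(\tau)-1)e_{a'}$.

\begin{lem}\label{lem:localring}
The kernel of the map from the lifting ring of $\DD_w$ to the unramified lifting ring is principal and is killed by $u$. The tangent space of $\DD_w$ in $H^1(G_{F_w},\ad\ov\varrho)$ is the direct sum of $H^1_\ur$ and the line spanned by a ramified class with values in $e_{\ov a}M_n(k)e_{\ov a'}$.
\end{lem}

\begin{proof}
A lift of type $\DD_w$ is given by a lift of $\ov\varrho(\varphi)$ and the coordinate $x_0$ of $\varrho(\tau)-1$ in the free rank one module $e_aM_ne_{a'}$. The relation $\varphi^{-1}\tau\varphi=\tau^q$ becomes $(a'-qa)x_0=0$.
\end{proof}

Let $K=\GL_n(\OO_{F_w})$, and let $K_0$ be the parahoric subgroup of matrices whose last row is $(0,\dots,0,*)$ modulo $\varpi_w$. Put $t=\diag(1,\dots,1,\varpi_w)$ and $\UU=[K_0tK_0]$.

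\begin{lem}\label{lem:K0}
Let $\pi$ be an irreducible generic representation of $\GL_n(F_w)$ over $\ov\Q_p$ with $\pi^{K_0}\ne0$. One of the following holds.
\begin{enumerate}
\item $\pi$ is unramified, and the characteristic polynomial of $\UU$ on $\pi^{K_0}$ is that of Frobenius on the parameter of $\pi$.
\item The parameter of $\pi$ has unramified semisimplification and a monodromy operator of rank one. The space $\pi^{K_0}$ is a line, on which $\UU$ acts by the eigenvalue of Frobenius on the image of the monodromy operator.
\end{enumerate}
\end{lem}

\begin{proof}
The representation has an Iwahori fixed vector, and its conductor is at most one \cite{JPSS}. So it is either an irreducible unramified principal series, or induced from unramified characters and one unramified twist of the Steinberg representation of $\GL_2$. The space $\pi^{K_0}$ is the spherical part of the Jacquet module for $\GL_{n-1}\times\GL_1$, and $\UU$ acts through $\GL_1$; compare \cite[\S 5]{Tho12}. By the geometric lemma, in the first case each of the $n$ characters occurs once on $\GL_1$. In the second case the only spherical constituent is the one which separates the two characters of the Steinberg factor. As for $n=2$, if their Frobenius eigenvalues are $b$ and $qb$, then $\UU$ acts by $b$.
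\end{proof}

Define $\operatorname{Tr}_t:\pi^{K_0}\to\pi^K$ by $\operatorname{Tr}_t(f)=[K:K_0]\int_K gt^{-1}f\,dg$, where $K$ has volume one.

\begin{lem}\label{lem:macdonald}
Let $\pi$ be unramified with Frobenius eigenvalues $a_1,\dots,a_n$, and let $A(X)=\prod_{j\ge2}(X-a_j)$. For $f\in\pi^K$ we have
\[\operatorname{Tr}_t\bigl(\UU A(\UU)f\bigr)=q^{n-1}A(qa_1)f.\]
\end{lem}

\begin{proof}
Let $\Phi$ be the spherical function of $\pi$. For $m\ge1$ we have $\UU^mf=\sum_\nu\nu t^mf$, where $\nu$ runs over the $q^{m(n-1)}$ unipotent matrices with last row $(y,1)$ and $y\in(\varpi_w\OO_{F_w}/\varpi_w^{m+1})^{n-1}$. Since $t^{-1}\nu t\in K$, we get
\[\operatorname{Tr}_t(\UU^mf)=[K:K_0]\,q^{m(n-1)}\Phi(t^{m-1})f.\]
The identity to be proved is therefore polynomial in the $a_i$, and we may assume that they are distinct. Macdonald's formula \cite[Ch.~V, \S 3]{Mac} gives, for $m\ge0$,
\[[K:K_0]\,q^{m(n-1)}\Phi(t^m)=\sum_i a_i^m\prod_{j\ne i}\frac{qa_i-a_j}{a_i-a_j}.\]
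Hence $\operatorname{Tr}_t\circ\,\UU A(\UU)$ acts on $f$ by $q^{n-1}\sum_iA(a_i)\prod_{j\ne i}(qa_i-a_j)/(a_i-a_j)$. Only the term $i=1$ survives, and it gives the result.
\end{proof}

\section{Setup}\label{sec:setup}

From now on the hypotheses of Theorem \ref{thm:main1} are in force. Since $n\ge3$, hypothesis (H3) implies that $\ov\rho_1$ and $\ov\rho_2$ are absolutely irreducible and non-isomorphic on $G_{F(\zeta_p)}$. By \cite[Theorem 2.1.1]{BLGGT} they extend to homomorphisms $\ov r_i:\Gamma\to\GG_{n_i}(k)$. Their sum $\ov r:\Gamma\to\GG_n(k)$ is Schur in the sense of \cite[Definition 2.1.6]{CHT}, and its image commutes with $s$.

\subsection{Automorphic forms}
At a split place we identify $G(F_v^+)$ with $\GL_n(F_{\tilde v})$. For each $\tau$ which induces a chosen place $\tilde v\mid p$, write the $\tau$-Hodge--Tate weights of $\rho$ as $\lambda_{\tau,j}+n-j$ with $\lambda_\tau$ dominant. Let $\V$ be the tensor product of the Weyl modules over $\OO$ with these highest weights.

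For $v\in S-S_p$, hypothesis (H2) says that the lifting ring of $\ov\rho|_{G_{F_{\tilde v}}}$ is formally smooth. All lifts to $\ov\Q_p$ therefore have isomorphic restrictions to inertia \cite[Lemma 1.3.4]{BLGGT}, and so have the same conductor exponent $f_v$. Let $U_v$ be the group of integral matrices with last row $(0,\dots,0,1)$ modulo $\varpi_{\tilde v}^{f_v}$. A generic representation of conductor $f_v$ has a unique $U_v$-fixed line \cite{JPSS}. At all other places let $U_v=G(\OO_{F_v^+})$, and put $U=\prod_vU_v$.

For an open subgroup $U'\subset U$, let $\mathcal A(U')$ be the module of functions
\[f:G(F^+)\backslash G(\A_{F^+}^\infty)\to\V\quad\text{with}\quad f(gh)=h_p^{-1}f(g)\text{ for }h\in U'.\]
Since $[F(\zeta_p):F]=p-1>n$, the group $G(F^+)$ has no element of order $p$. In particular $\mathcal A(U')/\varpi$ is the space of mod $p$ automorphic forms. The spherical Hecke operators at the good split places act on $\mathcal A(U')$, and $\ov\rho$ defines a maximal ideal $\m$ of the abstract Hecke algebra. We put $M=\mathcal A(U)_\m$ and let $\TT\subset\End_\OO(M)$ be the algebra generated by these operators. It is reduced.

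Let $\theta$ be the automorphism $g\mapsto{}^tg^{-1}$ of $G$. By (H1) the weights $\lambda_\tau$ lie in the lowest alcove, so $\V/\varpi$ is irreducible. There is thus a perfect pairing on $\V$ with $(hy,\theta(h)y')=(y,y')$. Each group $U'$ that we use satisfies $\eta^{-1}\theta(U')\eta=U'$ for a diagonal element $\eta$ supported at finitely many split places prime to $p$. We take $\eta_v=\diag(1_{n-1},\varpi_{\tilde v}^{-f_v})$ for $v\in S-S_p$, and $\eta_v=\diag(1_{n-j},\varpi_{\tilde v}^{-1}1_j)$ at a place of parahoric level with blocks $(n-j,j)$. Define
\begin{equation}\label{eq:pairing}
\langle f,f'\rangle_{U'}=\vol(U')^{-1}\int_{G(F^+)\backslash G(\A^\infty_{F^+})}\bigl(f(g),f'(\theta(g)\eta)\bigr)\,dg .
\end{equation}
This pairing is perfect, because the stabilizers have order prime to $p$. A change of variables shows that the adjoint of $[U'hU']$ is $[U'\eta^{-1}({}^th)\eta U']$ when $h$ is supported at split places prime to $p$. So the operators defined by diagonal matrices at such places are self-adjoint.

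\subsection{The sign}
An automorphic representation of $G$ which is spherical at the inert places has a base change $\Pi$. This is an isobaric sum of discrete conjugate self-dual representations, and is unramified at the inert places \cite[Corollaire 5.3]{Lab}. Suppose that the associated Galois representation lifts $\ov\rho$. Since $\ov\rho_2$ is not a cyclotomic twist of $\ov\rho_1$, no summand of $\Pi$ is residual. So $\Pi$ is either cuspidal or comes from an endoscopic pair, and in both cases it is generic. In the second case we call the eigenform \emph{endoscopic}.

We use the following case of the endoscopic classification \cite{Mok}, \cite[Theorem 1.7.1]{KMSW}, \cite{CZ}.

\begin{thm}\label{thm:arthur}
Let $\Pi$ be a regular algebraic representation of $\GL_n(\A_F)$, unramified at the inert places, which is an isobaric sum of one or two conjugate self-dual cuspidal representations. Let $\sigma_v$ be $\Pi_{\tilde v}$ at a split place, the spherical member of the local packet at an inert place, and the unique member of the local packet at an infinite place. Then $\sigma=\otimes_v\sigma_v$ is the only representation of $G(\A_{F^+})$, spherical at the inert places, which can be automorphic with base change $\Pi$. Its multiplicity is $1$ if $\Pi$ is cuspidal. For an endoscopic pair it is
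\[\tfrac12\Bigl(1+\prod_v\langle s,\sigma_v\rangle\Bigr).\]
Here $\langle\,\cdot\,,\sigma_v\rangle$ is the character of the local component group, normalized by a global Whittaker datum and a realization of $G$ as a pure inner twist.
\end{thm}

\begin{lem}\label{lem:sign}
\begin{enumerate}
\item The sign of an endoscopic pair depends only on the Hodge--Tate weights of $\rho_1$ and $\rho_2$.
\item Let $K^+/F^+$ be a totally real quadratic extension which is ramified only at places split in $F$. If the base changes of $\pi_1$ and $\pi_2$ to $FK^+$ are cuspidal, they form an endoscopic pair of sign $+$.
\end{enumerate}
\end{lem}

\begin{proof}
At a split place the component group is trivial. At an infinite place the parameter and the element $s$ are determined by the two sets of weights. At an inert place the spherical member has trivial character for a normalization adapted to $U_v$. Any other normalization multiplies the character by a power of the determinant which does not depend on the parameter \cite[\S\S 9--10]{GGP}. This proves (1).

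For (2), normalize over $K^+$ by base change of the data over $F^+$, composing the additive character with the trace. A place of $K^+$ which does not split in $FK^+$ lies above a place of $F^+$ which splits in $K^+$. Indeed, this is clear at infinity, and if $v$ is inert in both $F$ and $K^+$ then the place of $K^+$ above it splits in $FK^+$. The possibly nontrivial local factors thus come in equal pairs.
\end{proof}

We also need \cite[Theorems 4.2.1 and 4.4.1]{BLGGT} for the irreducible representations $\ov\rho_i$. They apply because $p>2(n+1)$, because $\ov\rho_i|_{G_{F(\zeta_p)}}$ is irreducible, and because Fontaine--Laffaille representations are potentially diagonalizable. Call a lift of $\ov r_i$ to $\ov\Z_p$ \emph{admissible} if it is unramified almost everywhere and is crystalline at $p$ with the Hodge--Tate weights of $\rho_i$.

\begin{thm}\label{thm:blggt}
\begin{enumerate}
\item Every admissible lift of $\ov r_i$ comes from a regular algebraic cuspidal representation of $\GL_{n_i}(\A_F)$.
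\item Let $Q$ be a finite set of split places outside $S$, and for $v\in Q$ let $\varrho_v$ be a lift of $\ov\rho_i|_{G_{F_{\tilde v}}}$ to $\ov\Z_p$. There is an admissible lift of $\ov r_i$, unramified outside $S\cup Q$, whose restriction at each $v\in Q$ lies on a common irreducible component of the local lifting ring with $\varrho_v$.
\end{enumerate}
\end{thm}

\section{Galois deformation theory}\label{sec:galois}

Let $\fg=\ad\ov r=M_n(k)$. The group $\Gamma$ acts on it by Lie algebra automorphisms which preserve the trace form. Conjugation by $s$ gives an orthogonal decomposition $\fg=\fh\oplus W$ into the block diagonal and block antidiagonal matrices. With $V=\Hom(\ov\rho_2,\ov\rho_1)$, we have $W=\operatorname{Ind}_{G_F}^\Gamma V$ and $V^c\cong V^\vee$. Let $L/F^+$ be the Galois extension cut out by $\ov r$ and $\omega$. Put $L_m=L(\zeta_{p^m})$ and $H=\ov\rho(G_{F(\zeta_p)})$.

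\begin{lem}\label{lem:group}
\begin{enumerate}
\item The groups $H^0(\Gamma,\fg)$, $H^0(\Gamma,\fg(1))$, $H^1(L/F^+,\fg)$ and $H^1(L_m/F^+,\fg(1))$ vanish.
\item The projectors onto eigenspaces of semisimple elements of $H$ span $\fh$.
\item $W\oplus W(1)$ is a direct sum of pairwise non-isomorphic absolutely irreducible $\Gamma$-modules.
\item If $W'$ and $W''$ are nonzero submodules of $W$, then $[W',W'']\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The space $\fg^H$ consists of the block scalar matrices. On it $G_F$ acts trivially and complex conjugation acts by $-1$, so both groups $H^0$ vanish. The group $H$ has no nontrivial normal $p$-subgroup. By \cite[Theorem A]{Gur}, its faithful representations of dimension at most $p-2$ are semisimple. This applies to self-extensions of $k^n$, so $H^1(H,\fg)=0$. The rest follows by inflation and restriction, since $[F(\zeta_p):F^+]$ is prime to $p$ and $\Gamma$ acts trivially on $\Gal(L_m/L)$.

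(2) The span in question is that of the semisimple elements of $H$. It surjects onto each $\ad\ov\rho_i$, because $\ov\rho_i(G_{F(\zeta_p)})$ is adequate \cite{GHTT}. An irreducible $H$-submodule of its orthogonal complement in $\fh$ therefore embeds in both $\ad\ov\rho_1$ and $\ad\ov\rho_2$. These modules are semisimple \cite{Ser}, and
\[\Hom_H(\ad\ov\rho_1,\ad\ov\rho_2)\cong\End_H(V)=k .\]
So the submodule is trivial, and is spanned by a block scalar matrix. This gives a linear relation between $\tr\ov\rho_1$ and $\tr\ov\rho_2$ on $H$, which is impossible.

(3) Either $W$ is absolutely irreducible, or $V\cong V^c$ and $W$ is the sum of the two distinct extensions of $V$ to $\Gamma$. If $W$ and $W(1)$ had a common constituent, then $V\cong V(1)$ or $V^c\cong V(1)$. In both cases $V\cong V(2)$. By (H3) and Schur's lemma this forces $\omega^2=1$ on $G_F$, which is false.

(4) By invariance of the trace form it is enough to show that $[\fh,W']=W$. If $W'=W$, use $[s,W]=W$. Otherwise $W'$ is the graph of an isomorphism $\iota:V\to V^c$ between the two off-diagonal blocks, and the submodule $[\fh,W']$ contains $[s,W']$, which is the graph of $-\iota$. If it were no larger, we would have $\iota\circ\ad(Y)=-\ad(Y)\circ\iota$ for all $Y\in\fh$. Applying this to $Y$, $Y'$ and $[Y,Y']$ shows that $[\fh,\fh]$ acts as zero on $V$. This is false for $n\ge3$.
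\end{proof}

\subsection{Deformation problems}
Let $R$ be the universal ring for deformations of $\ov r$ which are unramified outside $S$ and Fontaine--Laffaille at $S_p$, for the range of weights in (H1). See \cite[\S\S 2.2--2.4]{CHT}. We write $\DD_v$ for the local conditions and $\LL_v\subset H^1(\Gamma_v,\fg)$ for their tangent spaces. These conditions are formally smooth. They are stable under $s$, as are the conditions introduced below. So $s$ acts on the deformation rings, and each Selmer group is the sum of an even part with values in $\fh$ and an odd part with values in $W$.

By definition $d=\dim H^1_\LL(\Gamma,W)$. Shapiro's lemma identifies this group with the group $H^1_f(F,V)$ of extension classes which are unramified outside $S$ and Fontaine--Laffaille at $p$. Thus
\begin{equation}\label{eq:d}
d=\dim_k R^-/\m_{R^+}R^- .
\end{equation}

In the Greenberg--Wiles formula, a place $v\mid p$ contributes $[F_v^+:\Q_p]\sum_i\binom{n_i}2$ for $\fh$ and $[F_v^+:\Q_p]n_1n_2$ for $W$, by \cite[Corollary 2.4.3]{CHT} applied to $\ov\rho_1$, $\ov\rho_2$ and $\ov\rho$. A real place contributes $-\sum_i\binom{n_i}2$ and $-n_1n_2$. The other places contribute zero. So for each of $\fh$ and $W$, the Selmer group and the dual Selmer group have the same dimension. Fix cocycles $\xi_1,\dots,\xi_d$ which give a basis of $H^1_{\LL^\perp}(\Gamma,W(1))$.

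We next choose the level raising place. Take a finite Galois extension of $F^+$ which contains $L$ and through which the $\xi_i$ factor. Choose an unramified split place $w\notin S$ such that $\Frob_{\tilde w}$ is the prime-to-$p$ part of the image of the element $\sigma_0$ of (H4). Then Section \ref{sec:local} applies at $\tilde w$, and every $\xi_i$ is locally trivial at $w$.

\begin{defn}
A \textbf{Taylor--Wiles datum} of level $m\geq1$ is a finite set $Q$ of split places outside $S\cup\{w\}$, with a choice of $\tilde v$ and of an eigenvalue $\alpha_v$ of $\ov\rho(\Frob_{\tilde v})$ for each $v\in Q$. We require that $q_v\equiv1\pmod{p^m}$ and that $\ov\rho(\Frob_{\tilde v})$ is semisimple.
\end{defn}

Let $e_v\in\fh$ be the projector onto the $\alpha_v$-eigenspace. Following \cite[\S 4]{Tho12}, let $\DD_v$ consist of the direct sums of an unramified lift of $\ker e_v$ and a lift of $\operatorname{im}e_v$ on which inertia acts by scalars. If $\vartheta_v:\Gamma_v\to\F_p$ is a ramified character, then
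\begin{align*}
\LL_v&=H^1_\ur(\Gamma_v,\fg)\oplus k\,\vartheta_ve_v,\\
\LL_v^\perp&=\{\xi\in H^1_\ur(\Gamma_v,\fg(1)):\tr(e_v\xi(\Frob_{\tilde v}))=0\}.
\end{align*}
Let $R_Q$ be the deformation ring with these conditions at $Q$. Let $R_{Q,w}$ be the ring with, in addition, the condition $\DD_w$ at $w$. Write $\Delta_Q$ for the maximal $p$-quotient of $\prod_{v\in Q}k(\tilde v)^\times$. The scalar characters make $R_{Q,w}^+$ an $\OO[\Delta_Q]$-algebra, and taking coinvariants in $R_{Q,w}$ and $R_Q$ gives $R_{\varnothing,w}$ and $R$. Formula \eqref{eq:u} defines an element $u\in R_{Q,w}^+$.

The places of $Q$ change only the even Selmer conditions, and $w$ changes only the odd one. So if the even dual Selmer group vanishes, the even tangent space of $R_{Q,w}$ has dimension $|Q|$. By the choice of $w$, the odd dual Selmer group still has the basis $\xi_1,\dots,\xi_d$, and so the odd tangent space has dimension $d+1$. Fix cocycles $\phi_0,\dots,\phi_d\in Z^1(\Gamma,W)$ which give a basis of it, with $\phi_1,\dots,\phi_d$ unramified at $w$.

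\subsection{Heisenberg extensions}
The bracket $W\times W(1)\to\fh(1)$ defines cup products $\phi_j\cup\xi_i\in Z^2(\Gamma,\fh(1))$.

\begin{lem}
There are continuous cochains $z_{ij}:\Gamma\to\fh(1)$ with $\partial z_{ij}=\phi_j\cup\xi_i$.
\end{lem}

\begin{proof}
Let $v$ be a finite place and $Y\in H^0(\Gamma_v,\fh)$. The map $[Y,\cdot\,]$ preserves $\LL_v$, because $\DD_v$ is stable under infinitesimal conjugation. Under local duality, $Y$ pairs with $\phi_j\cup\xi_i$ to the invariant of $[Y,\phi_j]\cup\xi_i$, which is therefore zero. So $\phi_j\cup\xi_i$ is everywhere locally trivial. By Poitou--Tate duality, the group of such classes is dual to the group of everywhere locally trivial classes in $H^1(\Gamma,\fh)$. By the Chebotarev density theorem the latter lies in $H^1(L/F^+,\fh)=0$.
\end{proof}

Fix such cochains. Fix also a finite Galois extension $L'/F^+$ containing $L$ through which all $\phi_j$, $\xi_i$ and $z_{ij}$ factor, and a finite set $T\supset S\cup\{w\}$ outside which $L'$ is unramified. Explicitly,
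\[z_{ij}(gh)=z_{ij}(g)+gz_{ij}(h)-[\phi_j(g),g\xi_i(h)].\]
Let $Z$ be the closed commutator subgroup of $G_L$. Every cocycle with values in $\fg$ or $\fg(1)$ vanishes on $Z$. The formula shows that $z_{ij}|_Z$ is a $\Gamma$-equivariant homomorphism, and that for $g,h\in G_L$
\begin{equation}\label{eq:commutator}
z_{ij}(ghg^{-1}h^{-1})=[\phi_j(h),\xi_i(g)]-[\phi_j(g),\xi_i(h)].
\end{equation}

\begin{lem}\label{lem:span}
The matrices $\bigl(\tr(e\,z_{ij}(\gamma))\bigr)_{i,j}$, where $\gamma\in Z$ and $e$ is a projector as in Lemma \ref{lem:group}(2), span $M_{d\times(d+1)}(k)$.
\end{lem}

\begin{proof}
If not, Lemma \ref{lem:group}(2) gives scalars $b_{ij}$, not all zero, with $\sum b_{ij}z_{ij}|_Z=0$. Choose bases $(y_\mu)$ of $H^1(\Gamma_T,W)$ and $(y'_\nu)$ of $H^1(\Gamma_T,W(1))$ such that each member takes values in one irreducible summand, $W_\mu\subset W$ or $W'_\nu\subset W(1)$. Write
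\[\sum b_{ij}\,\phi_j\otimes\xi_i=\sum b'_{\mu\nu}\,y_\mu\otimes y'_\nu\ne0.\]

The $k$-span of the image of $(y_\mu,y'_\nu):G_L\to\prod_\mu W_\mu\times\prod_\nu W'_\nu$ is a $\Gamma$-submodule. If it were proper, Lemma \ref{lem:group}(3) would give a linear relation among the restrictions to $G_L$ of the $y_\mu$, or of the $y'_\nu$. This contradicts Lemma \ref{lem:group}(1), so the span is everything.

By \eqref{eq:commutator}, the $k$-bilinear map
\[\bigl((Y,Y'),(\widetilde Y,\widetilde Y')\bigr)\mapsto\sum b'_{\mu\nu}\bigl([\widetilde Y_\mu,Y'_\nu]-[Y_\mu,\widetilde Y'_\nu]\bigr)\]
vanishes on the image of $G_L\times G_L$, and hence identically. So $b'_{\mu\nu}[W_\mu,W'_\nu]=0$ for all $\mu$ and $\nu$. This contradicts Lemma \ref{lem:group}(4).
\end{proof}

\subsection{The choice of Taylor--Wiles primes}

\begin{prop}\label{prop:versal}
There is an integer $g>d(d+1)$ with the following property. Let $\RR$ be the ring of Section \ref{sec:algebra}, with $r$ chosen so that $\Lambda$ has $g$ variables. For every $m\ge1$ there are a Taylor--Wiles datum $Q$ of level $m$ with $|Q|=g$ and a surjection $\RR\to R_{Q,w}$ such that:
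\begin{enumerate}
\item The surjection commutes with the involutions.
\item The variable $u$ maps to the element \eqref{eq:u}.
\item The image of $x_0$ generates the kernel of $R_{Q,w}\to R_Q$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $Q=Q'\sqcup Q''$ with $|Q'|=d(d+1)$ and $|Q''|=\dim H^1(\Gamma_T,\fh(1))$.

\emph{Step 1: the set $Q''$.} Let $\xi\in H^1(\Gamma_T,\fh(1))$ be nonzero. By Lemma \ref{lem:group}(1) and (2), there are $\gamma\in G_{L_m}$, a semisimple $h\in H$ and an eigenprojector $e$ of $h$ with $\tr(e\xi(\gamma))\ne0$. As $h$ has order prime to $p$, it lifts to an element $\sigma\in G_{F(\zeta_{p^m})}$. The function $\tr(e\xi(\cdot))$ is nonzero at $\sigma$ or at $\gamma\sigma$. So there is a Taylor--Wiles prime $v\notin T$ of level $m$ with $\xi|_{\Gamma_v}\notin\LL_v^\perp$. Repeating this, we find $Q''$ such that no nonzero class of $H^1(\Gamma_T,\fh(1))$ lies in $\LL_v^\perp$ for all $v\in Q''$.

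For any $Q\supset Q''$, the even dual Selmer group now vanishes, even if we drop the condition at $w$. So the even tangent space has dimension $|Q|$, and by Poitou--Tate duality it surjects onto $H^1_\ur(\Gamma_w,\fh)$. The unramified class with value $e_{\ov a}$ on Frobenius moves $a$ and fixes $a'$. Hence $u$ is nonzero in the cotangent space $\m/(\varpi,\m^2)$ of $R_{Q,w}$.

\emph{Step 2: the set $Q'$.} By Lemma \ref{lem:span}, choose semisimple elements $h_l\in H$, eigenprojectors $e_l$ of $h_l$ and elements $\gamma_l\in Z$, for $1\le l\le d(d+1)$, such that the matrices
\[\Theta_l=\bigl(\tr(e_lz_{ij}(\gamma_l))\bigr)_{i,j}\]
form a basis of $M_{d\times(d+1)}(k)$. Let $L''/F^+$ be a finite Galois extension containing $L'L_m$ through which all cocycles of $\Gamma_T$ with values in $\fg(1)$ factor. Lift $h_l$ to an element $\sigma_l\in\Gal(L''/F(\zeta_p))$ of order prime to $p$. Choose distinct split places $v_l\notin T\cup Q''$, unramified in $L''$, with $\Frob_{\tilde v_l}=\gamma_l\sigma_l$. Both $\gamma_l$ and $\sigma_l$ fix $\zeta_{p^m}$. So $Q'=\{v_l\}$, with the projectors $e_l$, is a Taylor--Wiles datum of level $m$.

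Modulo the image of $Z$, the element $\Frob_{\tilde v_l}$ has order prime to $p$. Every class in $H^1(\Gamma_T,\fg(1))$ is therefore locally trivial at $v_l$. By Poitou--Tate duality there is a cocycle $\kappa_l\in Z^1(\Gamma_{T\cup\{v_l\}},\fh)$ which is locally trivial at every place of $T$, and whose class at $v_l$ is $\vartheta_{v_l}e_l$ modulo $H^1_\ur$. The $\kappa_l$ give linearly independent even tangent vectors of $R_{Q,w}$.

\emph{Step 3: a second order deformation.} Put $A_0=k[\epsilon_1,\dots,\epsilon_{d(d+1)}]/(\epsilon_l\epsilon_{l'})_{l,l'}$ and $\kappa=\sum\epsilon_l\kappa_l$. The lift $(1+\kappa)\ov r$ defines a surjection $R_{Q,w}^+\to A_0$. It kills $u$, since $\kappa$ is trivial at $w$. Put
\[J=R_{Q,w}^-\otimes_{R_{Q,w}^+}A_0,\qquad I=\m_{A_0}J.\]
Then $R_{Q,w}\otimes_{R^+_{Q,w}}A_0=A_0\oplus J$, with $J^2=0$.

Choose odd elements $x_0,\dots,x_d\in R_{Q,w}$ whose classes in the cotangent space are dual to $\phi_0,\dots,\phi_d$. They generate $R_{Q,w}^-$ over $R_{Q,w}^+$. The kernel of $R_{Q,w}\to R_Q$ is stable under the involution, is principal by Lemma \ref{lem:localring}, and its image in the cotangent space is the line spanned by $x_0$. So we may take $x_0$ to be a generator of it, and then $ux_0=0$.

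Put $\phi=\sum x_j\phi_j$ and $z_i=\sum_jx_jz_{ij}$. The universal deformation over $A_0\oplus J$ has a representative
\[(1+\phi+\psi)(1+\kappa)\ov r,\qquad\psi\in C^1(\Gamma,\fg\otimes I).\]
That this is a homomorphism means that $\partial\psi=-\kappa\cup\phi$. The representative is unramified at $Q''$, since the scalar characters there have values in $R_{Q,w}^+$ and become trivial in $A_0$. Using the trace form, put
\[\Omega_i=\psi\cup\xi_i-\kappa\cup z_i\in C^2(\Gamma,I(1)).\]
We have $\partial\Omega_i=-(\kappa\cup\phi)\cup\xi_i+\kappa\cup(\phi\cup\xi_i)=0$ by invariance of the trace form. So the local invariants of $\Omega_i$ sum to zero in $I$.

\emph{Step 4: the local invariants.} If $v\notin T\cup Q'$ is finite, all the cochains are unramified at $v$ and the invariant is zero. The infinite places contribute nothing as $p$ is odd.

If $v\in T$, then $\kappa|_{\Gamma_v}=\partial Y$ with $Y\in\fh\otimes\m_{A_0}$. Put $\psi'=\psi+[Y,\phi]$. Conjugation by $1+Y$ turns our representative into $(1+\phi+\psi')\ov r$ on $\Gamma_v$. This is a lift of type $\DD_v$ over the subring $k\oplus J$, so $\psi'$ is a cocycle with class in $\LL_v\otimes I$. Moreover
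\[\Omega_i+\partial(Y\cup z_i)=\psi'\cup\xi_i\quad\text{on }\Gamma_v.\]
Since $\xi_i$ lies in $\LL_v^\perp$, the invariant is again zero.

If $v=v_l$, then $\xi_i|_{\Gamma_v}=\partial\mu_i$ with $\mu_i\in W(1)$. The cochain $z'_{ij}=z_{ij}+\phi_j\cup\mu_i$ is an unramified cocycle on $\Gamma_v$, and
\[\Omega_i+\partial(\psi\cup\mu_i)=-\kappa\cup\sum_jx_jz'_{ij}\quad\text{on }\Gamma_v.\]
Unramified classes pair to zero. So the invariant is
\[b_l\,\epsilon_l\sum_jx_j\tr\bigl(e_lz'_{ij}(\gamma_l\sigma_l)\bigr),\]
where $b_l\in k^\times$ depends only on $\vartheta_{v_l}$. The function $\tr(e_lz'_{ij}(\cdot))$ is a homomorphism on the group generated by $\gamma_l\sigma_l$. If $\sigma_l$ has order $o$, then $(\gamma_l\sigma_l)^o$ is the product of the $o$ conjugates of $\gamma_l$ by powers of $\sigma_l$. On $Z$ we have $z'_{ij}=z_{ij}$, which is an equivariant homomorphism there, and $\sigma_l$ fixes $e_l$. So the value at $(\gamma_l\sigma_l)^o$ is $o\,(\Theta_l)_{ij}$. As $p\nmid o$, the value at $\gamma_l\sigma_l$ is $(\Theta_l)_{ij}$.

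\emph{Step 5: conclusion.} Put $\ov c_{ij}=\sum_lb_l(\Theta_l)_{ij}\epsilon_l$. These elements form a basis of $\m_{A_0}$, and reciprocity says that $\sum_j\ov c_{ij}x_j=0$ in $J$ for every $i$. Since the $x_j$ generate $R_{Q,w}^-$, we can choose lifts $c_{ij}\in R_{Q,w}^+$ of the $\ov c_{ij}$ such that
\[\sum_jc_{ij}x_j=0\quad\text{in }R_{Q,w}.\]
The element $u$ is nonzero in the cotangent space and maps to zero in $A_0$. So $u$ and the $c_{ij}$ are linearly independent in the even cotangent space, which has dimension $g=|Q|$. Completing them to a basis by even elements $t_1,\dots,t_r$ gives the required surjection.
\end{proof}

\section{Hecke modules at auxiliary level}\label{sec:hecke}

Let $Q$ be a Taylor--Wiles datum. For $v\in Q$ let $j_v$ be the rank of $e_v$, and let $\fp_v$ be the standard parahoric subgroup with blocks $(n-j_v,j_v)$. Let $\fp_{v,1}$ be the kernel of the map from $\fp_v$ to the maximal $p$-quotient of $k(\tilde v)^\times$ given by the determinant of the second block. Let $U_Q$ be obtained from $U$ by using $\fp_{v,1}$ at each $v\in Q$. Let $U_{Q,w}$ be obtained by also using $K_0$ at $w$.

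In \cite[\S 5]{Tho12} a summand of $\mathcal A(U_Q)_\m$ is attached to the eigenvalues $\alpha_v$. In terms of Jacquet modules, it is the part on which the parameters of the second block are congruent to $\alpha_v$. We call it $M_Q$. It is cut out by a $p$-adic limit of polynomials in commuting Hecke operators of diagonal matrices. Let $N_Q$ be the analogous summand of $\mathcal A(U_{Q,w})_\m$, further localized at $\UU\equiv\ov a$. Thus $M_\varnothing=M$, and we put $N=N_\varnothing$.

The following facts are \cite[Propositions 5.9 and 5.12, Lemma 6.4]{Tho12}, combined as in the proof of \cite[Theorem 6.8]{Tho12}.
\begin{itemize}
\item $M_Q$ and $N_Q$ are free over $\OO[\Delta_Q]$, and their coinvariants are Hecke equivariantly isomorphic to $M$ and $N$.
\item The Galois representation of an eigenform in $M_Q$ or $N_Q$ has type $\DD_v$ at $v\in Q$, with scalar character given by the action of $\Delta_Q$.
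\end{itemize}
Their proofs need the local components to be generic and the stabilizers to have order prime to $p$, both of which hold here. They do not need $\ov\rho$ to be irreducible.

\begin{prop}\label{prop:hecke}
\begin{enumerate}
\item There are surjections of $\OO[\Delta_Q]$-algebras from $R_Q^+$ and $R_{Q,w}^+$ onto the Hecke algebras of $M_Q$ and $N_Q$, which match characteristic polynomials of Frobenius with Hecke polynomials.
\item The Hecke algebras act semisimply on $M\otimes\ov\Q_p$ and $N\otimes\ov\Q_p$, with eigenspaces of dimension at most one.
\item $M_Q$ and $N_Q$ carry perfect $\OO[\Delta_Q]$-valued pairings for which $R_{Q,w}^+$ is self-adjoint. There is an $R_{Q,w}^+$-linear map $\beta:M_Q\to N_Q$ with $\langle\beta f,\beta f'\rangle=\langle uf,f'\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The Galois representation of an eigenform extends to a homomorphism $\Gamma\to\GG_n(\ov\Q_p)$ and satisfies local-global compatibility, by \cite[Theorem 2.1.1]{BLGGT} applied to the cuspidal summands of its base change. By \cite[Lemma 2.1.5]{CHT} we can conjugate it into $\GG_n(\ov\Z_p)$. The reduction has the two distinct conjugate self-dual constituents $\ov\rho_1$ and $\ov\rho_2$. An irreducible $G_F$-stable subspace cannot be isotropic, as it would then occur twice. So the reduction is an orthogonal direct sum, and after a further conjugation it equals $\ov r$.

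The resulting lift satisfies all our local conditions; at $w$ this follows from Lemma \ref{lem:K0}. Each eigenform thus gives a point of the relevant deformation ring. By \cite[Proposition 3.2]{ANT}, the even part of that ring is topologically generated by the coefficients of characteristic polynomials of Frobenius elements. Since the Hecke algebras are reduced and $\OO$-flat, (1) follows.

(2) This follows from Theorem \ref{thm:arthur}, the uniqueness of newvectors at $S-S_p$, and Lemma \ref{lem:K0}, since $\ov a$ is a simple eigenvalue.

(3) The idempotents which define $M_Q$ and $N_Q$ are self-adjoint for \eqref{eq:pairing}, and so are the spherical and diamond operators. Hence \eqref{eq:pairing} restricts to perfect $\OO$-valued pairings. The pairings we want are $\sum_{\delta\in\Delta_Q}\langle\delta f,f'\rangle[\delta]^{-1}$.

Let $\beta$ be the inclusion into level $U_{Q,w}$ followed by the idempotent $e$ for $\UU\equiv\ov a$. Since $\eta_w=t^{-1}$, we have
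\[\langle\beta f,\beta f'\rangle_{U_{Q,w}}=\langle f,ef'\rangle_{U_{Q,w}}=\langle f,\operatorname{Tr}_t(ef')\rangle_{U_Q}.\]
On the $K_0$-invariants of an unramified local component, $e=\UU A(\UU)/(aA(a))$ by Lemma \ref{lem:K0}. So $\operatorname{Tr}_t(ef')=uf'$ by Lemma \ref{lem:macdonald} and \eqref{eq:u}.
\end{proof}

\begin{prop}\label{prop:endoscopic}
\begin{enumerate}
\item Let $\lambda:R_Q^+\to\ov\Q_p$ be an eigensystem occurring in $M_Q$. Then $\lambda$ is endoscopic if and only if its Galois representation is reducible, if and only if it kills $R_Q^-\cdot R_Q^-$.
\item If $\varepsilon=-$, no endoscopic eigensystem occurs in $M_Q$.
\item If $\varepsilon=+$, then for every character $\nu:\Delta_Q\to\ov\Q_p^\times$ there is an endoscopic eigenform in $M_Q\otimes\ov\Q_p$ on which $\Delta_Q$ acts by $\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\lambda$ is endoscopic, it comes from a block diagonal lift of $\ov r$. This point of $R_Q$ is fixed by the involution, so it kills $R_Q^-$. If $\lambda$ kills $R_Q^-\cdot R_Q^-$, then a point of $R_Q$ above it kills $R_Q^-$. The corresponding lift then commutes with a matrix congruent to $s$, so it is reducible. If the Galois representation is reducible, its two summands give lifts of $\ov r_1$ and $\ov r_2$. They are admissible, because in the Fontaine--Laffaille range the reduction determines the weights. By Theorem \ref{thm:blggt}(1) and strong multiplicity one, $\lambda$ is endoscopic.

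(2) We have just seen that an endoscopic pair which contributes to $M_Q$ has the same weights as $(\pi_1,\pi_2)$. Apply Lemma \ref{lem:sign}(1).

(3) For $v\in Q$, consider the lifts of $\ov\rho_i|_{G_{F_{\tilde v}}}$ on which inertia acts through $\nu$ on the part lifting the $\alpha_v$-eigenspace, and trivially on the complementary part. Such a lift is determined by an arbitrary lift of Frobenius. So these lifts form a formally smooth quotient of the lifting ring of relative dimension $n_i^2$, which is an irreducible component. Let $\varrho_v$ be a point which lies on no other component.

Theorem \ref{thm:blggt} gives an endoscopic pair with this behaviour at $Q$, unramified outside $(S-S_p)\cup Q$, and with the weights of $(\pi_1,\pi_2)$. Its sign is $+$ by Lemma \ref{lem:sign}(1), so it descends to $G$. At $v\in Q$ the descent is an irreducible principal series. It is induced from an unramified representation of the first block and a twist by $\nu\circ\det$ of an unramified representation of the second, whose parameters are congruent to $\alpha_v$. It therefore contributes to $M_Q$ with character $\nu$.
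\end{proof}

\section{Proof of Theorem \ref{thm:main1} and Theorem \ref{thm:main2}}\label{sec:proof}

\subsection{Patching}
For each $m\ge1$ choose $Q_m$ and $\RR\to R_{Q_m,w}$ as in Proposition \ref{prop:versal}. Let $S_\infty=\OO[[\Z_p^g]]$, with augmentation ideal $\fa$. Choose surjections $\Z_p^g\to\Delta_{Q_m}$, and lift each map $S_\infty\to R_{Q_m,w}^+$ to a map $S_\infty\to P=\RR^+$.

The ranks of $M_{Q_m}$ and $N_{Q_m}$ over $\OO[\Delta_{Q_m}]$ do not depend on $m$. So modulo any open ideal there are only finitely many possibilities for these data, including the pairings and the map $\beta$. The usual diagonal argument, as in \cite{Dia,Man}, gives the following as limits along a subsequence.
\begin{enumerate}
\item[(a)] A local homomorphism $S_\infty\to P$.
\item[(b)] An ideal $\mathfrak b\subset R_\infty$, stable under the involution, and an equivariant isomorphism $R_\infty/(\mathfrak b,\fa)\cong R$.
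\item[(c)] $P$-modules $M_\infty$ and $N_\infty$ which are finite free over $S_\infty$. The action on $M_\infty$ factors through $R_\infty^+/\mathfrak b^+$.
\item[(d)] Isomorphisms $M_\infty/\fa\cong M$ and $N_\infty/\fa\cong N$, compatible with (b) and with a surjection $P\to R_{\varnothing,w}^+$.
\item[(e)] Perfect $S_\infty$-valued pairings on $M_\infty$ and $N_\infty$ for which $P$ is self-adjoint, and a $P$-linear map $\beta:M_\infty\to N_\infty$ with $\langle\beta f,\beta f'\rangle=\langle uf,f'\rangle$.
\end{enumerate}

Since $\dim P=g+1=\dim S_\infty$, both modules are maximal Cohen--Macaulay. A component of $\Spec P$ in the support of either one is finite over $\Spec S_\infty$ of the same dimension. It therefore contains a point above the prime $\fa$. By Proposition \ref{prop:hecke}(2), the fibre of the module at this point has dimension at most one. So all generic ranks are at most one.

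\begin{lem}\label{lem:support}
The component $X_1=\Spec\Lambda$ lies in the support of $M_\infty$ if and only if $\varepsilon=+$.
\end{lem}

\begin{proof}
If it does, a point of $X_1$ above $\fa$ gives an eigensystem in $M$ which kills $R^-\cdot R^-$. So $\varepsilon=+$ by Proposition \ref{prop:endoscopic}(1) and (2).

Suppose that $\varepsilon=+$, and let $\nu$ be a character of $\Z_p^g$ of finite order. For large $m$ it factors through $\Delta_{Q_m}$. By Proposition \ref{prop:endoscopic}(1) and (3), the finitely generated $\OO$-module
\[Y_m=M_{Q_m}\otimes_P\Lambda\otimes_{S_\infty,\nu}\OO[\nu]\]
is then infinite. Equivalently, $\varpi^jY_m\ne\varpi^{j+1}Y_m$ for all $j$. For each $j$ this is a property of a finite quotient of the patching data, so it holds in the limit. Thus $\nu$ lies in the support of $M_\infty\otimes_P\Lambda$ over $S_\infty$. The characters of finite order are Zariski dense in $\Spec S_\infty$. So this module has dimension $g+1$, and its support is all of $X_1$.
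\end{proof}

\begin{prop}\label{prop:almost}
Suppose that $\varepsilon=+$, or that $d=0$, or that $M\ne0$. Then $M_\infty\cong R_\infty^\varepsilon$ and $M\cong R^\varepsilon$. If $\varepsilon=+$, then also $\mathfrak b=0$.
\end{prop}

\begin{proof}
If $d=0$, then $R_\infty=\Lambda$ is regular and $R_\infty^-=0$. So $M_\infty$ is free of rank at most one over $\Lambda$, and $M_\infty\cong R_\infty^\varepsilon$ by Lemma \ref{lem:support}.

Suppose that $d\ge1$. Then $M_\infty\ne0$, by hypothesis or by Lemma \ref{lem:support}. Let $\ov P$ be the image of $P$ in $\End(M_\infty\oplus N_\infty)$. It is finite over $S_\infty$ and has dimension $g+1$. Since $P$ is Gorenstein, $\Hom_{S_\infty}(\ov P,S_\infty)$ and $\Hom_P(\ov P,P)$ are both canonical modules of $\ov P$, and so are isomorphic. Hence the functors $\Hom_{S_\infty}(-,S_\infty)$ and $\Hom_P(-,P)$ are isomorphic on $\ov P$-modules. This turns (e) into unimodular pairings which satisfy the hypothesis of Proposition \ref{prop:classify}. By (c), $M_\infty$ has rank zero on $X_3$. That proposition and Lemma \ref{lem:support} give $M_\infty\cong R_\infty^\varepsilon$.

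It follows that $\mathfrak b^+$ kills $R_\infty^\varepsilon$. If $\varepsilon=+$, this says that $\mathfrak b^+=0$. For either sign, $\mathfrak b^+$ kills $R_\infty^-$. So an element $y\in\mathfrak b^-$ satisfies $y^2\cdot y=0$, and $y=0$ because $R_\infty$ is reduced. Therefore
\[M\cong R_\infty^\varepsilon/\fa R_\infty^\varepsilon=\bigl(R_\infty/(\mathfrak b,\fa)\bigr)^\varepsilon\cong R^\varepsilon.\qedhere\]
\end{proof}

\subsection{The positive sign}
Assume that $\varepsilon=+$. Proposition \ref{prop:almost} proves Theorem \ref{thm:main1} in this case. We now prove parts (3) and (4) of Theorem \ref{thm:main2}. If $d=0$ we put $D=1$.

Since $M\cong R^+$, we have $\TT\cong R^+=R_\infty^+/\fa$. This ring is Gorenstein because $M$ is self-dual. As $R_\infty^+$ is free over $S_\infty$, the ring $\TT$ is a complete intersection if and only if $R_\infty^+$ is. For $d=0$ we have $R_\infty^+=\Lambda$, and for $d=1$ we have $R_\infty^+=\Lambda[[y]]/(Dy)$. In general $R_\infty^+$ is a quotient of the power series ring over $\Lambda$ in the variables $y_{jl}=x_jx_l$ with $1\le j\le l\le d$. The kernel has height $d(d+1)/2$ and lies in the square of the maximal ideal. It contains the $d^2$ linearly independent quadrics $\sum_{j\geq1}c_{ij}y_{jl}$. So it needs at least $d^2$ generators, and $d^2>d(d+1)/2$ for $d\ge2$. This proves (3).

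Let $\mathfrak e$ be the kernel of $R_\infty^+\to\Lambda$. Both $(x_1,\dots,x_d)$ and its product with $B$ are regular sequences in $\Lambda[[x_1,\dots,x_d]]$. By \cite[Corollary 2.3.10]{BH}, the annihilator of $(x_1,\dots,x_d)$ in $R_\infty$ is therefore generated by $D$. Since $R_\infty$ is reduced, it follows that $\Ann_{R_\infty^+}(\mathfrak e)=DR_\infty^+$. The self-duality of $R_\infty^+\cong M_\infty$ identifies this ideal with
\[\Hom_{S_\infty}(\Lambda,S_\infty)\subset\Hom_{S_\infty}(R_\infty^+,S_\infty).\]
The ring $\Lambda$ is regular and finite over $S_\infty$ of the same dimension, hence free over it. So this description is compatible with reduction modulo $\fa$, and
\[\Ann_\TT(\mathfrak e\TT)=D\TT.\]
By Proposition \ref{prop:endoscopic}(1), the endoscopic eigensystems are exactly those which kill $\mathfrak e$. As $\TT$ is reduced and $\OO$-flat, we conclude that
\begin{equation}\label{eq:stable}
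\TT^{\mathrm{st}}=\TT/D\TT,\qquad\lambda(D)\ne0\ \text{ for every endoscopic }\lambda.
\end{equation}

On the other hand, $R_\infty^-/\mathfrak eR_\infty^-$ is the $\Lambda$-module with generators $x_1,\dots,x_d$ and relation matrix $B$. Since $R=R_\infty/\fa$, for endoscopic $\lambda$ with values in $\OO$ the module $R^-\otimes_{\TT,\lambda}\OO$ has relation matrix $\lambda(B)$. Hence
\begin{equation}\label{eq:orders}
\#\bigl(R^-\otimes_{\TT,\lambda}\OO\bigr)=\#\bigl(\OO/\lambda(D)\bigr)=\#\bigl(\TT^{\mathrm{st}}\otimes_{\TT,\lambda}\OO\bigr)<\infty.
\end{equation}

Now let $\lambda$ be the eigensystem of $(\pi_1,\pi_2)$, and let $\fp$ be the kernel of the map $R\to\OO$ given by $\rho_1\oplus\rho_2$. The left side of \eqref{eq:orders} is the order of $(\fp/\fp^2)^-$. The Pontryagin dual of $\fp/\fp^2$ is the Selmer group of $\ad\rho\otimes E/\OO$ over $F^+$ defined by our deformation conditions. These conditions are formally smooth, so the local subgroups are divisible. They are thus the images of the tangent spaces in characteristic zero, which are the Bloch--Kato subspaces $H^1_f$. By Shapiro's lemma the odd part of this Selmer group is $H^1_f(F,\Hom(\rho_2,\rho_1)\otimes E/\OO)$. This proves (4).

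\subsection{The negative sign}
By Proposition \ref{prop:almost}, the next statement completes the proof of Theorem \ref{thm:main1}.

\begin{prop}
If $\varepsilon=-$ and $d>0$, then $M\ne0$.
\end{prop}

\begin{proof}
Choose a prime $\ell$ which is unramified in $L$, splits completely in $F$, and is congruent to $1$ modulo $8$ and modulo every prime below $S$. Put $K^+=F^+(\sqrt\ell)$ and $F'=FK^+$. The places of $S$ split in $K^+$, and $K^+$ is linearly disjoint from $L$ over $F^+$. So the base change of $(\pi_1,\pi_2)$ to $F'$ satisfies all our hypotheses. Its sign is $+$ by Lemma \ref{lem:sign}(2). Let $R'$ and $\TT'$ be its deformation ring and Hecke algebra. Then $R'^+\cong\TT'$, so $R'$ is finite over $\OO$.

Restriction of deformations gives an equivariant map $R'\to R$. It is surjective, because restriction to a subgroup of index two is injective on $H^1(\Gamma,\fg)$. So $R$ is finite over $\OO$. The local conditions are smooth, and the Selmer and dual Selmer groups of $\fg$ have the same dimension. Hence $R$ has a presentation with no more relations than variables \cite[Corollary 2.2.12]{CHT}. It is therefore flat over $\OO$, and $R^-[1/p]\ne0$ by \eqref{eq:d}.

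Choose $\lambda:R^+\to\ov\Q_p$ in the support of $R^-$, and let $\varrho$ be the Galois representation given by a point of $R$ above it. The pullback of $\lambda$ to $\TT'$ lies in the support of $R'^-$. By \eqref{eq:orders}, applied over $F'$ after enlarging $\OO$, it is not endoscopic. So $\varrho|_{G_{F'}}$ is irreducible and comes from a cuspidal representation, by Proposition \ref{prop:endoscopic}(1). By soluble descent \cite[Lemma 2.2.2]{BLGGT}, $\varrho$ comes from a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\A_F)$. This descends to $G$ by Theorem \ref{thm:arthur}. By local-global compatibility the descent has weight $\V$ and level $U$, so it contributes to $M$.
\end{proof}

It remains to prove parts (1) and (2) of Theorem \ref{thm:main2}. By self-duality, $(M/\varpi)[\m]$ is dual to $M/\m M\cong R^\varepsilon/\m_{R^+}R^\varepsilon$. This has dimension $1$ if $\varepsilon=+$, and dimension $d$ if $\varepsilon=-$ by \eqref{eq:d}. This proves (1).

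If $\varepsilon=+$, then (2) follows from \eqref{eq:stable}, because $D$ is a unit exactly when $d=0$. If $\varepsilon=-$, then every eigenform in $M$ is stable by Proposition \ref{prop:endoscopic}(2), and $M\ne0$ exactly when $d>0$. This completes the proof of Theorem \ref{thm:main2}. \qed

\begin{rem}\label{rem:examples}
For examples, let $A/\Q$ be an elliptic curve without complex multiplication. Take $\rho_1=H^1(A)\otimes\psi_1$ and $\rho_2=\psi_2$, where the $\psi_i$ are algebraic Hecke characters with $\psi_i\psi_i^c=\chi^{-i}$. Assume that the weights of $\rho$ are distinct and that all ramification is at split places. Let $p$ be large, with the places above it split in $F/F^+$. Then (H1) holds, and (H2) holds because the local Weil--Deligne representations are pure. By Serre's open image theorem, the commutator subgroup of $G_F$ has image $\SL_2(\F_p)\times1$, which gives (H3). For (H4), choose $\tau\in G_F$ such that $z=\omega(\tau)^{-1}$ satisfies $z^4\ne1$. Multiplying $\tau\tau^c$ by a suitable element of the commutator subgroup gives an element $\sigma_0$ with $\omega(\sigma_0)=z^{-2}$, with eigenvalues $1$ and $z^4$ on $\ov\rho_1$, and with eigenvalue $z^2$ on $\ov\rho_2$.

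Any example yields others with $d$ as large as we please. Choose $j$ rational primes which split completely in $L$ and modulo which every prime below $S$ is a nonzero $p$-th power. Let $K/\Q$ be cyclic of degree $p$ and ramified exactly at these primes. The hypotheses persist over $FK$. By the Greenberg--Wiles formula, the Selmer group of $W$ with no condition at the chosen primes has dimension at least $j$. Its classes become unramified at these primes over $F^+K$, and restriction is injective. So $d\ge j$ over $FK$.
\end{rem}

\end{document}
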